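\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\title{A simple stable group which is not algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Problem}[Theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\gp}[1]{\langle #1\rangle}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\wt}{\widetilde}
\begin{document}
\maketitle

\begin{abstract}
We construct an infinite torsion-free simple group whose first order theory is stable. Every nontrivial element is a product of three conjugates of any other, and centralizers of nontrivial elements are abelian and malnormal. The group is obtained from a free group by repeatedly gluing on surfaces and extending centralizers.
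\end{abstract}

\section{Introduction}
Groups will be regarded as structures in the pure group language, and ``simple'' will mean simple as an abstract group. Sela \cite{SelaVIII} proved that nonabelian free groups are stable. Pillay \cite{Pillay} then showed how much they share with the hypothetical bad groups of finite Morley rank: they are definably simple, and their maximal abelian subgroups are self-normalizing and intersect trivially. The likeness stops at simplicity. No group elementarily equivalent to a free group is simple, because its finitely generated subgroups are residually nilpotent.

The Cherlin--Zilber conjecture predicts that an infinite simple group of finite Morley rank is algebraic, and one would like to know whether stability alone already forces something of this kind. As far as we know, all previous examples of infinite simple stable groups come from fields, being Chevalley groups and their variants. There are positive results under extra hypotheses \cite{Kar}, while the natural candidates for a counterexample, existentially closed CSA groups, have the independence property \cite{JMN}. (A group is {\em CSA} if its maximal abelian subgroups are malnormal.) We prove:

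\vspace{2mm}\noindent
{\em Theorem (A).} There is a countably infinite subgroup $G$ of $SL_2(\mathbb C)$ such that
\newline (i) $Th(G)$ is stable,
\newline (ii) for all nontrivial $a,g\in G$, $g$ is a product of three conjugates of $a$, so that every model of $Th(G)$ is simple,
\newline (iii) $G$ is torsion-free and CSA.

\vspace{2mm}\noindent
Being simple and torsion-free, $G$ is not an algebraic group over an algebraically closed field, nor a Chevalley group, twisted or not, over any field. Its centralizers are free abelian of infinite rank, so it is not superstable and the conjecture itself is untouched.

The group is a union of {\em towers}. These resemble the towers of Sela \cite{SelaVI} and Kharlampovich and Myasnikov \cite{KM}, except that a surface floor is not required to retract onto its base. Dropping the retractions is what permits (ii). Write $A\leq N$, and call $A$ {\em strong} in $N$, if every finite subset of $N$ lies in a subgroup which is a tower over $A$. Ordinary inclusion of groups is written $\subset$. Stability will come from the following description of types.

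\vspace{2mm}\noindent
{\em Theorem (B).} Every isomorphism between nonabelian strong subgroups of models of $Th(G)$ is elementary. If $M\subset N$ are models, then $M\prec N$ if and only if $M\leq N$.

\vspace{2mm}\noindent
The construction is an amalgamation along strong embeddings, as in \cite{Hr}. Fra\"\i ss\'e limits of limit groups were studied in \cite{KMS}, and the theory of free projective planes \cite{HP} is a combinatorial analogue. The difficulty is to control the nonstandard models, and here Sela's quantifier elimination and stability theorems do not apply. We use neither.

Section 2 treats towers and their ultraproducts. In section 3 we use differentials with coefficients in a skew field to obtain a criterion for being strong. Our independent subgroups are the $L^2$-independent subgroups of \cite{AJ}; semicontinuity of $L^2$-Betti numbers has also been applied to elementary embeddings in \cite{Mac}. The central argument is in sections 4 and 5. Three independent copies of an elementary extension generate a group with an automorphism of order three, and we play this automorphism against the canonical JSJ decomposition. This replaces Sela's bound on rigid and solid solutions \cite{SelaIII}. It shows that elementary substructures are strong, which is a counterpart for arbitrary models of Perin's theorem on hyperbolic groups \cite{Perin}. Theorems (A) and (B) are proved in section 6, and section 7 lists some problems.

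We assume basic model theory, Bass--Serre theory and surface topology. A subgroup is {\em elliptic} in a tree if it fixes a point. A subgroup $X$ is {\em root-closed} if $g^n\in X$ with $n\neq0$ implies $g\in X$. We end the introduction with the three main results which we quote.

\begin{Fact}[{\cite[Theorem 9.5]{GL}}]\label{jsj}
Let $L$ be a finitely generated nonabelian torsion-free CSA group, and $P$ a trivial or nonabelian subgroup relative to which $L$ is freely indecomposable. Call a subgroup {\em rigid} if it is elliptic in every $L$-tree with abelian edge groups in which $P$ is elliptic. Then $L$ acts cocompactly on a bipartite tree $J$, invariant under automorphisms preserving the conjugacy class of $P$, such that
\newline (i) edge groups are nontrivial, and $P$ and all noncyclic abelian subgroups are elliptic,
\newline (ii) the vertex groups of one kind are distinct maximal abelian subgroups,
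\newline (iii) those of the other kind are nonabelian. Each of these is rigid, or else is the group of a compact surface whose boundary subgroups are rigid and correspond bijectively to the incident edges, of which they are the stabilizers. A nonabelian $P$ lies in a rigid vertex group.
\end{Fact}

\begin{Fact}[{\cite[Main Theorem and its relative version]{Gui}}]\label{rips}
Let a finitely generated torsion-free group $L$ act minimally and nontrivially on an $\R$-tree, with a subgroup $P$ elliptic. Suppose that tripods have trivial stabilizer, and that an arc with nontrivial stabilizer has the same stabilizer as its subarcs. Then $L$ splits freely relative to $P$, or the action is a graph of actions in which each vertex action is simplicial, or has dense orbits on a line, or is dual to an arational foliation of a compact surface.
\end{Fact}

Recall that a group is {\em locally indicable} if each nontrivial finitely generated subgroup maps onto $\Z$. Let ${\cal N}(N)$ be the von Neumann algebra of a group $N$, and ${\cal U}(N)$ its algebra of affiliated operators, which is its Ore localization at the non-zero-divisors \cite[Chapter 8]{Lueck}. Let $\D(N)$ be the division closure of $\Q N$ in ${\cal U}(N)$. If $X\subset N$ then $\D(X)\subset\D(N)$. Elements of distinct cosets $gX$ are right linearly independent over $\D(X)$, as one sees by clearing denominators and comparing supports.

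\begin{Fact}[\cite{JL}]\label{rank}
If $N$ is locally indicable then $\D(N)$ is a skew field. Given a matrix over the integral group ring of the free group $F_n$, its rank over $\D(X)$ is a locally constant function of $X$ on the space of marked locally indicable quotients $X$ of $F_n$.
\end{Fact}

\section{Towers}
Call a group {\em admissible} if it is locally indicable and embeds in some $SL_2(k)$, with $k$ of characteristic $0$, so that the image has no nontrivial unipotent element. All embeddings in $SL_2$ below are of this kind. Two elements of the image with a common eigenline commute, and admissible groups are torsion-free and CSA. The class is closed under subgroups and ultraproducts, hence under directed unions. (For local indicability, note that if a finitely generated group has finite abelianization then finitely many relations witness this.)

A compact connected surface is {\em large} if it has negative Euler characteristic and is not a pair of pants, a twice punctured projective plane or a once punctured Klein bottle. These three exceptions carry no arational foliation. We define floors and towers by simultaneous induction.

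\begin{Definition}\label{floor}
A {\em floor} over a group $B$ is one of the following.
\newline (a) (Free.) $B*\Z$.
\newline (b) (Abelian.) $B*_E(E\times\Z)$, where $E\neq1$ is maximal abelian in $B$.
\newline (c) (Surface.) The fundamental group of a connected space obtained from disjoint classifying spaces of $B$ and of towers $B_1,\dots,B_m$, by gluing each boundary component of one large surface with nonempty boundary to a homotopically nontrivial loop.
\newline
A {\em tower over $B$} is obtained from $B$ by finitely many successive floors. It is {\em plain} if $m=0$ in all its surface floors. A {\em tower} is a tower over the trivial group.
\end{Definition}

The next lemma uses a method of Shalen \cite{Sha}.

\begin{Lemma}\label{linear}
Let $B$ be admissible. Then so is its free product with an admissible group, and so is any floor over $B$, even allowing arbitrary admissible $B_j$ in (c). Any embedding of $B$ in $SL_2(k)$ extends to these groups after enlarging $k$.
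\end{Lemma}
{\em Proof.} Suppose that $g_1,\dots,g_n\in SL_2(k)$ have no zero entries, and that $\lambda_1,\dots,\lambda_n$ are nonconstant Laurent monomials in some indeterminates. Then
\[ \tr\prod_j g_j\,\diag(\lambda_j,\lambda_j^{-1})\ \mbox{ is nonconstant.} \tag{$*$}\]
Indeed, substitute powers of one indeterminate so that no $\lambda_j$ becomes constant. The leading coefficient is then a product of entries of the $g_j$.

For an abelian floor, diagonalize $E$. Elements of $B\setminus E$ have no zero entries, so by $(*)$ we may send the new generator to $\diag(\lambda,\lambda^{-1})$. For a free product, conjugate the factors so that their nontrivial elements have no zero entries, and then conjugate one of them by $\diag(\lambda,\lambda^{-1})$. Elements not conjugate into a factor get transcendental trace.

Now consider a surface $\Sigma$. Joining the $B_j$ to $B$ by arcs only adds a free factor, so we may assume $m=0$. If $\Sigma$ is not a once punctured torus, it can be cut along disjoint curves into a planar surface with at least four boundary components. Joining these curves to $B$ by arcs, we may assume that $\Sigma$ is either planar or a once punctured torus.

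Cut $\Sigma$ into pairs of pants. Enlarge each pants group by amalgamating every cuff in $\partial\Sigma$ with its centralizer in $B$. The floor is then the group of a graph of groups in which $B$ and the enlarged pants groups are joined through abelian vertices. There is one abelian vertex for each interior curve and one for each conjugacy class of centralizers involved, and each edge group is the whole of its abelian vertex group.

We embed the enlarged pants groups with matching traces. In the planar case give the interior curves algebraically independent traces over $k$. An enlarged pants group is the free product of the abelian groups of two cuffs, the third cuff being interior. The free product case embeds it so that the third cuff has transcendental trace, which a field automorphism moves to the prescribed value.

For the torus the enlarged group is $E*\gp a$, with cuffs $c\in E$, $a$ and $ac$. Put
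\[ a=g\,\diag(\lambda,\lambda^{-1})\,g',\qquad g'=wg^{-1}(c-1)^{-1},\]
where $g$ is generic and $w$ is antidiagonal with $\det g'=1$. Then $\tr(a(c-1))=0$, so $\tr(a)=\tr(ac)$. For $e\in E$ the matrix $(c-1)^{-1}e$ is not scalar, since otherwise $c=-e^2$. So $g'eg$ has no zero entries, and for $e\neq1$ neither do $g^{-1}eg$ and $g'eg'^{-1}$. Hence $(*)$ gives an embedding.

These embeddings fit together to a representation of the floor. Bend it along each edge by a generic element of the torus centralizing the edge group, using independent indeterminates. The axis of a hyperbolic element passes each abelian vertex along edges from different orbits, and each other vertex along edges whose groups have no common eigenline. So its trace has the form $(*)$, and we have the required embedding.

Local indicability passes to free products, and to abelian floors since the retraction onto $B$ has free kernel. A plain surface floor is a torsion-free one-relator product of $B$ and a free group, so is locally indicable by \cite[Theorem 4.2]{Howie}. \qed

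\vspace{3mm}\noindent
From now on the groups over which we build towers are admissible.

\begin{Remark}\label{basic}
(i) If $B\subset B'$, the floors of a tower $T$ over $B$ can be attached to $B'$ instead. The resulting tower $T\otimes_BB'$ contains $T$. If $B'$ is a tower over $B$ then $T\otimes_BB'=B'\otimes_BT$. A tower over $B'$ is the union of the corresponding towers over the large finitely generated subgroups of $B'$. So $\leq$ is transitive, and $B\leq B'$ implies $T\leq T\otimes_BB'$.
\newline (ii) If $T$ is a tower over $B$, then $T*F$ is a plain tower over $B$ for some finitely generated free group $F$.
\newline (iii) A plain surface floor over $B$ has the form $\gp{B*F,s\mid sus^{-1}=v}$, where $F$ is free and $\gp u,\gp v$ are nonconjugate maximal abelian subgroups of $B*F$.
\newline (iv) Let $T$ be a plain tower over $B$. Then $B$ is root-closed in $T$. If $y\in T$ conjugates a nontrivial element of $B$ into $C_T(w)$, where $1\neq w\in B$, then $y\in C_T(w)B$. If $y$ conjugates a nonabelian subgroup of $B$ into $B$, then $y\in B$.
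\newline (v) Towers are finitely presented, and their abelian subgroups are finitely generated.
\end{Remark}
{\em Proof.} (i) and (v) follow from normal forms, and (ii) by adding arcs. For (iii), cut the surface along an essential two-sided curve such that each component of the complement meets $\partial\Sigma$. Part (iv) reduces to a single floor. In a free or surface floor $B$ is malnormal. In an abelian floor, compare an element with its image under the retraction onto $B$. \qed

\begin{Definition}
Let $L$ be admissible and $P\subset L$ trivial or nonabelian. A {\em cut} of $L$ over $P$ is an expression of $L$ as a floor over a subgroup $L_0\supset P$, where arbitrary groups $L_1,\dots,L_m$ are allowed in place of the $B_j$. A decomposition $L=L_0*L_1$ with both factors nontrivial and $P\subset L_0$ also counts as a free cut. The $L_j$ are the {\em pieces}. We call $L$ {\em tight} over $P$ if it has no cut over $P$.
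\end{Definition}

The pieces of a free or surface cut form a malnormal family. An abelian cut $L_0*_E(E\times\Z)$ has a {\em character} $L\to\Z$, which kills $L_0$ and is the identity on $\Z$. For a surface cut, consider the two-sided simple closed curves $\gamma$ which are not boundary parallel and bound neither a disc nor a M\"obius band. Each is dual to an $L$-tree $S_\gamma$ whose edge groups are maximal abelian. Such curves fill a large surface, so a subgroup elliptic in every $S_\gamma$ is conjugate into a piece.

\begin{Lemma}\label{tight}
A finitely generated $L\neq1$ is tight over $P$ if and only if it is nonabelian, has no free cut over $P$, and its tree $J$ satisfies:
\newline $(\dagger)$ there is no large surface vertex, and each abelian vertex group is the root closure of the group generated by its incident edge groups.
\newline
In this case refine $J$ by cutting each once punctured Klein bottle along its nonseparating two-sided curve, inserting a cyclic vertex, and call the nonabelian vertex groups {\em blocks}. Then:
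\newline (i) Blocks are elliptic in every $L$-tree with root-closed abelian edge groups in which $P$ is elliptic.
\newline (ii) Let $L\subset Y$, and consider a cut of $Y$ over $P$. If it is a free or surface cut, then $L$ is conjugate into a piece, and lies in the piece containing $P$ if $P\neq1$. If it is abelian, its character kills all noncyclic abelian subgroups of $L$.
\end{Lemma}
{\em Proof.} Nontrivial free abelian groups and closed hyperbolic surface groups have cuts, and a large surface vertex with boundary gives a cut. An abelian vertex group is finitely generated modulo its incident edge groups, so gives an abelian cut if $(\dagger)$ fails there. Thus the conditions are necessary.

Assume the conditions. Part (i) is clear for rigid vertex groups. The action of a surface vertex group on its minimal subtree is dual to a system of curves \cite[Theorem III.2.6]{MS}, none of which bounds a M\"obius band since edge groups are root-closed. On the three exceptional surfaces the only such curve is the one we have cut along. This proves (i).

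For a free or surface cut of $Y$, (i) puts each block in a conjugate of a piece. As the edge groups of $J$ are nontrivial, malnormality shows that it is the same conjugate for all vertex groups, and that it contains $L$. For an abelian cut the character kills the blocks by (i), hence all vertex groups by $(\dagger)$, hence all noncyclic abelian subgroups. This proves (ii), and taking $Y=L$ shows that $L$ is tight. \qed

\vspace{3mm}\noindent
Let $L\subset N$ be tight over $P$, with $L$ and $P$ finitely generated. A {\em twist} of $L$ in $N$ is a homomorphism $L\to N$ which fixes $P$ pointwise and is a conjugation on each vertex group of $J$. We use the same word for its image. We call $L$ {\em solid} in $N$ if all its twists are injective. The twists of a solid group are then solid too.

A homomorphism from the group of the graph of groups $L\backslash J$ is given by maps $h_v$ on the vertex groups, together with elements $h_e$. Here, if $e$ joins a block $v$ to an abelian vertex $z$, then $h_e$ conjugates $h_v$ to $h_z$ on the edge group. Up to conjugation, twists arise from the inclusion by multiplying each $h_e$ by an element of the centralizer of $h_z(L_z)$.

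For the next two proofs let $v_0$ be a block containing $P$, and fix finite sets $F_v\subset L_v$ which together with the edges generate $L$. Enlarge them so that $F_{v_0}$ contains generators of $P$, and so that for each block, $\gp{F_v}$ is nonabelian and $F_v$ contains a nontrivial element $w_e$ of each incident edge group. By $(\dagger)$ we may also assume that each element of $F_z$, for $z$ abelian, has a power which is a product of edge group elements from the adjacent $F_v$.

\begin{Lemma}\label{bounded}
Let admissible groups $Y_i$ act without inversion on simplicial trees $S_i$, with no nontrivial element fixing a path of length three. Let $Y$ and $S$ be their ultraproducts. Let $L$ be solid in $Y$ over $P$, and suppose that $P$ preserves the connected component of a vertex $o\in S$. Then some twist of $L$ preserves a component of $S$, namely that of $o$ if $P\neq1$.
\end{Lemma}
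{\em Proof.} We use the nonstandard distance on $S$. For $w\neq1$ let $\|w\|$ be its translation length and $Min(w)$ its axis or fixed set, so that $w$ moves $x$ by $\|w\|+2\,dist(x,Min(w))$. Commuting nontrivial elements either have the same axis, or have intersecting fixed sets of diameter at most $2$.

For each block choose a vertex $x_v$ minimizing the largest displacement by $h_v(F_v)$, except that $x_{v_0}=o$ if $P\neq1$. Let $s$ be the maximum of $1$ and these displacements. For abelian $z$ choose $x_z$ in $Min$ of a nontrivial element of $h_z(L_z)$. It is moved $O(s)$ by $h_z(F_z)$. If $e$ joins $v$ to $z$, then $h_ex_v$ is within $s$ of $Min(h_z(w_e))$. Multiplying $h_e$ by a nonstandard power of $h_z(w_e)$ brings $h_ex_v$ within $O(s)$ of $x_z$. After this twist every element of $L$ moves $x_{v_0}$ by $O(s)$. If $s$ is finite we are done.

Otherwise divide distances by $s$ and take standard parts, to get an action of $L$ on an $\R$-tree. A nontrivial element fixing an arc is hyperbolic in $S$, and its fixed set is the limit of its axis. If two elements fix a common arc, their commutator fixes a long path in $S$, so they commute and have the same fixed set. As the twist is injective, the hypotheses of Fact \ref{rips} on stabilizers hold, and arc stabilizers are abelian and root-closed.

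A block realizing $s$ has no fixed point. This is by minimality of $x_v$, except when it is $v_0$ and $P\neq1$. In that case the nonabelian group $P$ fixes only the limit of $o$, which $F_{v_0}$ moves. Apply Fact \ref{rips} to the minimal subtree. A vertex action on a line with dense orbits would give a free or abelian cut over $P$, and a foliated surface would give a free or surface cut. So the tree is simplicial, contradicting Lemma \ref{tight}(i). \qed

\begin{Proposition}\label{push}
Let $Y_i$ be a tower over $X_i$, and let $Y$, $X$ be the ultraproducts along any ultrafilter, possibly principal. If $L$ is solid in $Y$ over $P\subset X$, then some twist of $L$ lies in $X$.
\end{Proposition}
{\em Proof.} Adding a free factor does not change centralizers, so we may assume the towers plain. Let $Y_i'$ be the lowest stage of $Y_i$ into which the $i$th coordinate of $F_v$ can be conjugated for every block $v$. Let $Y'$ be the ultraproduct of the $Y_i'$.

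We first twist $L$ into $Y'$, using Remark \ref{basic}(iv). Conjugate the maps $h_v$ of the blocks, adjusting the $h_e$, so that $h_v(F_v)\subset Y'$. If $P\neq1$ this already holds for $v_0$. Conjugate each $h_z$ so that one incident edge has $h_e=1$. The other $h_e$ can now be multiplied into $Y'$ by elements of the centralizer of $h_z(L_z)$. Then $h_z(F_z)\subset Y'$, since $Y'$ is root-closed.

Suppose $Y_i'\neq X_i$ for almost all $i$. Some $F_v$ is not conjugate into the previous stage. So it is not elliptic in the Bass--Serre tree of the top floor of $Y_i'$, if this floor is free or abelian, or in some $S_\gamma$, if it is a surface floor. Apply Lemma \ref{bounded} to these trees. A twist of $L$ acts on a component of their ultraproduct, with root-closed abelian edge groups, with $P$ elliptic, and with some block not elliptic. This contradicts Lemma \ref{tight}(i). \qed

\section{Differentials and strong subgroups}
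Let $N$ be admissible and $X\subset N$. Let $\Omega_X$ be the left $\D(N)$-vector space with generators $dx$, for $x\in X$, and relations $d(xy)=dx+x\,dy$. It comes by extension of scalars from the space $\Omega_X^0$ defined in the same way over $\D(X)$. Write $d_X(a/B)$ for the dimension of the span of the finite tuple $da$ in $\Omega_X$, modulo $dB$. Call $X$ {\em independent} in $N$ if $\Omega_X\to\Omega_N$ is injective.

The group $X$ acts affinely on $\Omega_X$ by $x\cdot\omega=x\omega+dx$. Each $x\neq1$ has the unique fixed point $\xi(x)=(1-x)^{-1}dx$, and commuting elements have the same fixed point. In an HNN extension identifying two nontrivial abelian subgroups $E,E'$ of $B$, the relations say exactly that $s\cdot\xi(E)=\xi(E')$. This determines $ds$ and leaves $\Omega_B$ unchanged. So by Remark \ref{basic}(ii) and (iii), $B$ is independent in any tower over $B$.

\begin{Lemma}\label{open}
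Let $a,b$ be finite tuples with $d_X(a/b)\leq r$. There are a tuple $c$ from $X$ and a quantifier-free formula true of $(a,b,c)$, every realization $(a',b',c')$ of which in an admissible group satisfies $d_{\gp{a',b',c'}}(a'/b')\leq r$. In particular elementary substructures are independent.
\end{Lemma}
{\em Proof.} The inequality follows from the differentials of finitely many relations among finitely many elements $a,b,c$. That it does so is a bound on the difference of the ranks of two matrices over the group ring. Apply Fact \ref{rank}. \qed

\vspace{3mm}\noindent
From now on we assume that each finitely generated subgroup of $N$ embeds in an ultraproduct of towers. The analytic step in the next proof follows Peterson and Thom \cite{PT}.

\begin{Lemma}\label{sep}
If $x,y\in X\subset N$ do not commute, then $\xi(x)\neq\xi(y)$ in $\Omega_X$.
\end{Lemma}
{\em Proof.} Applying the linear form $dg\mapsto g-1$, we see that $\xi(x)=\xi(y)$ if and only if $dx,dy$ are linearly dependent. So by Lemma \ref{open} it suffices to treat plain towers. We use induction along the steps $B\subset B'$, where $B'$ is $B*\gp s$, or an abelian floor, or the HNN extension in Remark \ref{basic}(iii). In the last two cases use the bipartite tree whose vertices are the cosets of $B$ and the centralizers of the edge groups.

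Suppose $\xi(x)=\xi(y)$ in $\Omega_{B'}$. By induction $\gp{x,y}$ is not elliptic, so it contains a hyperbolic element $g$. We find $\eta\in{\cal U}(B')$ such that $(x-1)\eta$ and $(y-1)\eta$ are in ${\cal N}(B')$, while the $\ell^2$-norms of the $(g^n-1)\eta$ are unbounded.

If $B'=B*\gp s$, let $f$ be the linear form with $f(dB)=0$ and $f(ds)=1$, and let $\eta=-f(\xi(x))$. For $h\in\gp{x,y}$ we have $(h-1)\eta=f(dh)\in\Z B'$, which has one term for each edge between $B$ and $hB$.

Otherwise $\Omega_{B'}=\Omega_B$. Take an abelian vertex $E$ on the axis of $g$. For $h\in\gp{x,y}$,
\[(h-1)(\xi(E)-\xi(x))=h\cdot\xi(E)-\xi(E)=\sum_jp_j\omega_j,\]
where the $p_jB$ are the cosets on the path from $E$ to $hEh^{-1}$. Each $\omega_j\in\Omega_B^0$ is a difference of fixed points of noncommuting elements of $B$, so is nonzero by induction. The terms for $g^n$ are $n$ translates of the terms for $g$. Apply a linear form defined over $\D(B)$ which does not kill all the terms for $g$. Then multiply on the right by a non-zero-divisor of ${\cal N}(B)$ which clears the denominators in the terms for $x$, $y$ and $g$. This gives $\eta$, since terms supported on distinct cosets are orthogonal.

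Now $\gp{x,y}$ is Zariski dense in $SL_2$, so nonamenable by the Tits alternative. By Kesten's theorem $(x-1)^*(x-1)+(y-1)^*(y-1)$ is invertible in ${\cal N}(B')$. So $\eta\in{\cal N}(B')$, and $\|(g^n-1)\eta\|_2\leq2\|\eta\|_2$, a contradiction. \qed

\vspace{3mm}\noindent
Say that $s\in N$ is {\em linked} to $X$ if $sys^{-1}$ commutes with $x$ for some nontrivial $x,y\in X$. Then $s\cdot\xi(y)=\xi(x)$, so $\Omega_X\to\Omega_{\gp{X,s}}$ is onto. A {\em linked extension} of $X$ is obtained by adjoining finitely many elements in turn, each linked to the group so far. Call $X$ {\em firm} in $N$ if $\Omega_X\to\Omega_{X'}$ is injective for every linked extension $X'\subset N$.

Consider also the bipartite graph whose vertices are the cosets $pX$ and the maximal abelian subgroups $E$ of $N$, adjacent when $pXp^{-1}\cap E\neq1$. Call $X$ {\em pure} in $N$ if this graph is a forest. After translation a cycle in it has the form
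\[p_0X,\ E_1,\ p_1X,\ \dots,\ E_m,\ p_mX,\qquad p_0=p_m=1.\]
Choose nontrivial $x_j,y_j\in X$ with $p_{j-1}x_jp_{j-1}^{-1}$ and $p_jy_jp_j^{-1}$ in $E_j$. They show that $s_j=p_{j-1}^{-1}p_j$ is linked to $X$. To {\em adjoin the cycle} is to adjoin the $s_j$. A {\em hull} of $X$ is a pure subgroup reached from $X$ in finitely many steps, each adjoining finitely many cycles.

\begin{Lemma}\label{pure}
(i) Independent subgroups are firm, and firm subgroups are pure.
\newline (ii) Purity is transitive, and is preserved by ultraproducts and by shrinking $N$. The pieces of a cut of $L$ are pure in $L$.
\newline (iii) If $X$ is finitely generated over an independent subgroup, then it has a firm linked extension and it has a hull. Hulls of $X$ lie in every pure $L\supset X$. If an automorphism of $L$ of finite order preserves $X$, then it preserves some hull.
\newline (iv) Let $X$ be pure, let $E_1,\dots,E_n$ be maximal abelian subgroups of $X$ which are pairwise nonconjugate in $X$, and let $E_j\subset E_j'\subset C_N(E_j)$. Then the amalgam of $X$ with the $E_j'$ along the $E_j$ embeds naturally in $N$.
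\end{Lemma}
{\em Proof.} (i) Given a cycle, consider $\sum_jp_j(\xi(x_{j+1})-\xi(y_j))$, with indices modulo $m$. It is nonzero in $\Omega_X$, by Lemma \ref{sep} and the linear independence of cosets. Once the cycle is adjoined it becomes $\sum_j(\xi(E_{j+1})-\xi(E_j))=0$. So $X$ is not firm. The first assertion is clear.

(ii) If $X\subset L$ with $L$ pure, a cycle for $X$ projects to a closed walk in the forest of $L$ which passes each abelian vertex at most once. So all the $p_j$ lie in $L$. This gives transitivity. Purity is a first order property of the pair $(N,X)$, and shrinking $N$ gives a subgraph. For a malnormal subgroup the graph is a union of stars, and for the base of an abelian floor it is the Bass--Serre tree with some leaves added.

(iii) Let $A$ be the independent subgroup. The finite dimension of $\Omega_X/\Omega_A$ does not increase under linked extensions. It drops whenever the map of differentials is not injective, in particular when a cycle is adjoined. This gives existence. We saw in (ii) that cycles stay in $L$, and we may adjoin whole orbits of cycles at a time.

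(iv) The Bass--Serre tree of the amalgam maps locally injectively, hence injectively, to the forest of $X$. \qed

\vspace{3mm}\noindent
Our inductions will be on the rank $b(L/P)$ of the abelianization of $L$ modulo $P$. Suppose $L$ is finitely generated over $P$ and has a cut over $P$. Then $L_0$ is finitely generated over $P$, the other pieces are finitely generated, and $b(L_0/P)<b(L/P)$. For a surface cut this follows from local indicability and the inequality
\[b(L/P)\geq b(L_0/P)+\sum_{j\geq1}(b(L_j)-1)-\chi(\Sigma),\]
and the other cases are clear. When $P=1$, any piece can serve as $L_0$.

\begin{Proposition}\label{local}
(i) A pure finitely generated subgroup which is tight over a finitely generated $P$ is solid.
\newline (ii) If $1\leq N$, then every pure finitely generated subgroup of $N$ is a tower. The class of groups with $1\leq N$ is closed under ultraproducts, pure subgroups and elementary equivalence.
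\end{Proposition}
{\em Proof.} (i) Replace each abelian vertex group of $L\backslash J$ by its centralizer in $N$. The resulting group embeds in $N$ by Lemma \ref{pure}(iv), and up to conjugation any twist of $L$ is the restriction of one of its automorphisms.

(ii) Let $N$ be an ultraproduct, possibly principal, of groups in the class, and let $L\neq1$ be pure and finitely generated. It lies in an ultraproduct of towers inside $N$. By (i) and Proposition \ref{push}, $L$ has a cut over $1$. The pieces are pure, so are towers by induction on $b(L)$. Hence $L$ is a tower. Taking hulls, we get $1\leq X$ for every pure $X\subset N$, including $N$ itself. Finally elementary substructures of ultrapowers are independent, hence pure. \qed

\vspace{3mm}\noindent
From now on $1\leq N$. We need to pass from tightness over an infinitely generated subgroup to tightness over finitely generated ones.

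Form $N^+$ from $N$ by extending one maximal abelian subgroup $E$ in each conjugacy class to $E\times Z_E$, with $Z_E$ free abelian of infinite rank. The kernel of the retraction $\pi:N^+\to N$ is the free product of groups $Z_E$, one for every maximal abelian $E\subset N$. A {\em deformation} of $X\subset N$ over $P$ is a homomorphism $\delta:X\to N^+$ fixing $P$ pointwise, with $\pi\delta$ the inclusion.

If $X$ is tight over $P$, both finitely generated, then every deformation is a twist in $N^+$. Indeed by Lemma \ref{tight}(i) the image of each block is conjugate into $N$, and by $(\dagger)$ so is the image of each abelian vertex group. Conversely every twist in $N$ has the form $\epsilon\delta$, with $\delta$ a deformation and $\epsilon:N^+\to N$ some retraction, at least when $P\neq1$: multiply the $h_e$ by distinct new generators, and let $\epsilon$ give these their intended values.

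\begin{Lemma}\label{approx}
Let $A$ be nonabelian, and let $L=\gp{A,l}$ be pure in $N$ and tight over $A$, with $l$ finite. There is a finitely generated nonabelian $P_0\subset A$ such that whenever $P_0\subset P\subset A$, and $X$ is $\gp{P,l}$ or a hull of it,
\newline (i) every deformation of $X$ over $P$ extends to one of $L$ over $A$,
\newline (ii) $X$ is tight over $P$.
\end{Lemma}
{\em Proof.} Fix an embedding $N\subset SL_2(k)$. By Hilbert's basis theorem, finitely many of the equations over $A$ satisfied by $l$ imply all of them, in $SL_2$ of any extension of $k$. Let $P_0$ contain their coefficients.

First let $X=\gp{P,l}$. Then (i) holds since the embedding extends to $N^+$. Suppose $X$ has a cut, with $P$ in the piece $X_0$. Replace $X_0$ by $\gp{A,X_0}$, obtaining a group $Y\supset X$ and a homomorphism $Y\to L$. By Lemma \ref{linear} and the choice of $P_0$, the inclusion $X\to Y$ extends to $L\to Y$ over $A$. The two maps are inverse, so $L$ has a cut over $A$, a contradiction.

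For (i) in general, it is enough to show that deformations $\delta,\delta'$ which agree on a subgroup also agree on the elements $s_j$ of a cycle for that subgroup. Write $\delta'(s_j)=z_j\delta(s_j)$ with $z_j\in\ker\pi$. By the CSA property $z_j$ commutes with $\delta(x_j)$. Hence $z_j'=\delta(p_{j-1})z_j\delta(p_{j-1})^{-1}$ is conjugate within $\ker\pi$ to an element of $Z_{E_j}$. From $s_1\cdots s_m=1$ we get $z_1'\cdots z_m'=1$. The $E_j$ are distinct, so abelianizing $\ker\pi$ gives $z_j=1$ for all $j$.

Finally let $X$ be a hull, with a cut over $P$. If it is a free or surface cut, the piece containing $P$ contains $\gp{P_0,l}$ by Lemma \ref{tight}(ii). Being malnormal it contains all linked extensions, hence $X$, which is absurd. An abelian cut $X_0*_E(E\times\gp t)$ gives a deformation which fixes $X_0$ and moves $t$. For $1\neq w\in E$ it is not a conjugation on $\gp{w,t}\cong\Z^2$. But it extends to $L$, and is a twist on $\gp{P',l}$ for all large finitely generated $P'\subset A$. A twist is a conjugation on each noncyclic abelian subgroup, so this is a contradiction. \qed

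\begin{Proposition}\label{crit}
For nonabelian $A\subset N$ the following are equivalent.
\newline (i) $A\leq N$.
\newline (ii) Every pure finitely generated subgroup which is tight over a finitely generated nonabelian $P\subset A$ has a twist in $A$.
\newline (iii) $A$ is independent, and no firm $L\neq A$ which is finitely generated over $A$ is tight over $A$.
\newline
In this case every pure subgroup which is finitely generated over $A$ is a tower over $A$, and so $A\leq X$ for every pure $X\supset A$.
\end{Proposition}
{\em Proof.} (i) implies (ii) by Propositions \ref{local}(i) and \ref{push}.

Next observe that if $L$ is pure and finitely generated over a nonabelian $B$, then $L$ is a tower over a pure subgroup $L_0$ which is finitely generated and tight over $B$. Indeed, for any cut of $L$ over $B$ the other pieces are towers by Proposition \ref{local}, and we use induction on $b(L/B)$. If $L$ is firm then so is $L_0$, being independent in $L$. Taking $B=A$ and using Lemma \ref{pure}(iii), we see that (iii) implies (i).

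Assume (ii). Let $p$ be a finite tuple from $A$ generating a nonabelian group $P$. Take a pure finitely generated $L\supset P$ with $d_L(p)=d_N(p)$. Take $L_0$ as above for $B=P$, and a twist $L_0\to A$. This twist is injective, so $d_A(p)\leq d_{L_0}(p)=d_N(p)$. Thus $A$ is independent.

Now let $L=\gp{A,l}$ be pure and tight over $A$, and take $P_0$ from Lemma \ref{approx}. A hull of $\gp{P_0,l}$ has a twist $\epsilon\delta$ into $A$. Extend $\delta$ to $L$. Then $\epsilon\delta$ is a retraction of $L$ onto $A$. For every finitely generated $P$ with $P_0\subset P\subset A$, it is a twist on a hull of $\gp{P,l}$, hence injective there. So $L=A$. This gives (iii), and with the observation above it gives the last assertion. \qed

\section{Automorphisms of order three}
Dyer and Scott \cite{DS} proved that the fixed subgroup of a finite order automorphism of a free group is a free factor. We need a relative statement of this kind for towers.

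Let $K$ be trivial or a nonabelian tower, and $H$ a tower over $K$. Let $\gp\sigma\cong\Z/3$ act on $H$, preserving $K$. Put $\Gamma=H\rtimes\gp\sigma$ and $\Delta=K\rtimes\gp\sigma$. Let ${\cal C}(\Gamma,\Delta)$ be the bipartite graph whose vertices are the subgroups of $\Gamma$ of order three and the cosets $g\Delta$, a subgroup being adjacent to the cosets which it fixes. When $K=1$, this graph is connected if and only if $\sigma$ is central.

\begin{Proposition}\label{three}
If $H$ is tight over a nonabelian subgroup $P$ of $\gp{K,C_H(\sigma)}$, then ${\cal C}(\Gamma,\Delta)$ is connected.
\end{Proposition}
{\em Proof.} For a vertex or edge $v$ of a $\Gamma$-tree write $H_v=H\cap\Gamma_v$. By a {\em defect} of $(\Gamma,\Delta)$ we mean a bipartite $\Gamma$-tree, with {\em ordinary} vertices and one orbit of {\em special} vertices, such that $\Delta$ fixes an ordinary vertex, $\Gamma$ does not, and the following holds at each special vertex $v$. Every element of order three in $\Gamma_v$ fixes exactly one edge at $v$, and either
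\newline (1) $\Gamma_v=1$, or
\newline (2) $H_v$ is the group of a large surface, possibly closed, and the edges at $v$ with $H_e\neq1$ correspond bijectively to its boundary subgroups, which are the $H_e$, or
\newline (3) $H_v$ is a maximal abelian subgroup $E$ of $H$, $\Gamma_v$ is its normalizer, and all edges at $v$ have the same group $H_e=E'$, a proper root-closed subgroup of $E$.

The action of $H$ on a defect is acylindrical, and each element of order three fixes exactly one ordinary vertex. In type (3) such an element of $\Gamma_v$ has no nonzero fixed vector in $E/E'$, since this would give a second fixed edge.

\vspace{2mm}\noindent
{\em Claim 1.} A defect gives a cut of $H$ over $P$.

The ordinary vertex $o$ fixed by $\sigma$ is fixed by $K$ and by $C_H(\sigma)$, hence by $P$. It is not fixed by $H$. Consider the subtree reached from $o$ along edges with $H_e\neq1$. If $H$ does not preserve it, we get a free cut. If it does, the subtree contains a special vertex of type (2) or (3), whose $H$-orbit gives a surface cut or an abelian cut.

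\vspace{2mm}\noindent
{\em Claim 2.} Let $z$ be a vertex of a $\Gamma$-tree, with $\Gamma_z$ the normalizer of a maximal abelian subgroup $E$ of $H$. If $K\neq1$, assume that $\Delta$ fixes another vertex. Let $E'$ be the root closure of the group generated by the incident $H_e$ and by the $C_E(\tau)$, for $\tau\in\Gamma_z$ of order three. If $E'\neq E$ then there is a defect.

The group $\Gamma_z/E'$ acts affinely on $(E/E')\otimes\R$, with $E/E'$ acting by translations. The incident groups $\Gamma_e$ have finite image, so have fixed points, and elements of order three have unique fixed points. Choose such points equivariantly. Replace $z$ by a star whose leaves are the chosen points, and attach each old edge to its leaf. Do this over the whole orbit of $z$, and collapse the old edges. The result is a defect of type (3).

\vspace{2mm}\noindent
By Claim 1 it remains to prove, without any tightness assumption:

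\vspace{2mm}\noindent
{\em Claim 3.} Either ${\cal C}(\Gamma,\Delta)$ is connected or $(\Gamma,\Delta)$ has a defect.

We use induction on $b(H)$. If $H=K$ the graph is connected. If $H$ is abelian, then either $\sigma$ is central or Claim 2 applies to a one-point tree. Otherwise $H$ is nonabelian and has a cut over $K$, so by Lemma \ref{tight} one of three cases holds. In each we find either a defect, or a $\Gamma$-tree $S$ in which $\Delta$ is elliptic and every edge group has torsion.

{\em Case 1: $H$ has a free cut over $K$.} Then $\Gamma$ splits over a finite group with $\Delta$ elliptic. If $K=1$ this is Stallings' theorem on ends. If $K\neq1$, apply that theorem to $\Gamma*_\Delta(\Delta\times\Z)$, noting that $\Delta\times\Z$ is one-ended. Take a splitting with one edge. If the edge group is trivial, subdivision gives a defect of type (1). Otherwise let $S$ be its tree.

If Case 1 fails, $\Gamma$ acts on the tree $J$ of Fact \ref{jsj} for $(H,K)$.

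{\em Case 2: $J$ has a large surface vertex $v$.} Collapse the edges which do not meet the orbit of $v$. If $\Gamma_v=H_v\times\Z/3$, let $S$ be the resulting tree. (For a closed surface $\sigma$ is then central and we are done.) Otherwise, by Nielsen realization, $\Gamma_v$ acts faithfully and properly on the hyperbolic plane. Its elements of order three are rotations, so they normalize no boundary subgroup and no subgroup of order three but their own. Attach to $v$, equivariantly, one leaf for each subgroup of $\Gamma_v$ of order three. This gives a defect of type (2).

{\em Case 3: at some abelian vertex $z$ of $J$, with group $E$, the root closure $E^0$ of the group generated by the incident $H_e$ is proper.} Claim 2 applies unless $\Gamma_z$ contains an element of order three acting trivially on $E/E^0$. In that event $\Gamma_z/E^0=(E/E^0)\times\Z/3$. Let $\Gamma_z^0$ be the preimage of $\Z/3$. It contains the incident edge groups and all torsion of $\Gamma_z$. Replacing $\Gamma_z$ by $\Gamma_z^0$ in the graph of groups gives a subgroup $\Gamma^0$ with $\Gamma=\Gamma^0*_{\Gamma_z^0}\Gamma_z$. Let $S$ be the tree of this amalgam.

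In each case $H\backslash S=\Gamma\backslash S$, and $S$ gives a cut of $H$ over $K$, or in Case 3 a sequence of cuts. The pieces $H_j$ are pure in $H$ and have smaller $b$. They are towers, and the one containing $K$ is a tower over $K$, by Propositions \ref{local} and \ref{crit}. Let $\Gamma_j$ be the corresponding vertex groups. Apply induction to $(\Gamma_j,\Delta)$ if $1\neq K\subset H_j$, and otherwise to $\Gamma_j$ with any subgroup of order three.

Suppose that all the resulting graphs are connected. The remaining vertex groups of $S$ have just one subgroup of order three. So for each vertex of $S$, the subgroups of order three fixing it lie in one component of ${\cal C}(\Gamma,\Delta)$. Adjacent vertices share such a subgroup, and every such subgroup fixes a vertex. Hence ${\cal C}(\Gamma,\Delta)$ is connected.

Suppose instead that some $\Gamma_j$ has a defect $S_j$. If each incident edge group $\Gamma_e$ of $S$ fixes an ordinary vertex of $S_j$, we blow up the vertex to $S_j$, attach the edges at these ordinary vertices, and collapse the edges of $S$. This is a defect of $(\Gamma,\Delta)$. In type (3) the special groups remain maximal abelian, by malnormality in Cases 1 and 2, and because they are not conjugate to $E^0$ in Case 3.

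If $H_e$ is trivial or cyclic, then $\Gamma_e$ has a central element of order three, so it does fix an ordinary vertex. Otherwise we are in Case 3, and $\Gamma_e=\Gamma_z^0$ is elliptic in $S_j$ by acylindricity. If it fixes no ordinary vertex, it is the stabilizer of a special vertex of type (3), since $E^0$ is maximal abelian in $H_j$. Attach the edge there and collapse as before. We get a $\Gamma$-tree with a vertex of stabilizer $\Gamma_z$, all of whose edges have the same $H_e=E'$, properly contained in $E^0$. An element $\tau\in\Gamma_z$ of order three has no nonzero fixed vector in $E^0/E'$. So $E'C_E(\tau)$ has infinite index in $E$, and Claim 2 gives a defect. \qed

\section{Elementary extensions}
In this section $N$ is nonabelian, $1\leq N$, and $M\prec N$. Let $N_1=N,N_2,N_3,\dots$ be a Morley sequence over $M$ in a coheir of $tp(N/M)$, inside an elementary extension $\bar N$. Then $1\leq\bar N$ by Proposition \ref{local}. Equations are stable formulas in the linear group $\bar N$, so the sequence is totally indiscernible over $M$ for quantifier-free formulas. Hence the cyclic permutation of $N_1,N_2,N_3$ extends to an automorphism $\sigma$ of the group they generate, fixing $M$. For a subgroup or tuple $X$ of $N$, write $X_i$ for its copy in $N_i$, and $\wt X=\gp{X_1,X_2,X_3}$.

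The types $tp(N_2N_3/N_1)$ and $tp(N_3/N_1N_2)$ are finitely satisfiable in $M$. This has two consequences.

First, let $B\subset\gp{N_2,N_3}$ be finitely generated over $M$. By Hilbert's basis theorem there are retractions $\rho:\gp{N,B}\to N$ with $\rho(B)=M$, preserving any one given quantifier-free formula. We call them {\em specializations}. When using one we take $B$ large enough for the finitely many elements involved.

Secondly, Lemma \ref{open} gives $d_{\bar N}(a_1/N_2N_3)=d_{\bar N}(a_1/M)$ and $d_{\bar N}(a_2/N_3)=d_{\bar N}(a_2/M)$ for all tuples $a$ from $N$. So the spaces $\Omega_{N_i}/\Omega_M$ have direct sum in $\Omega_{\bar N}/\Omega_M$. It follows that if $M\subset X\subset N$ and $X$ is independent, then $\wt X$ is independent in $\bar N$. In particular $\wt N$ is pure in $\bar N$, and $1\leq\wt N$.

\begin{Lemma}\label{triple}
Let $M\subset A\subset N$ with $A$ independent. Let $L=\gp{A,l}$ be firm in $N$ and tight over $A$, with $l$ finite. Then $\wt L$ is pure in $\wt N$ and tight over $\wt A$.
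\end{Lemma}
{\em Proof.} Let $\beta=d_L(l/A)$, so that $\Omega_{\wt L}/\Omega_{\wt A}$ has dimension at most $3\beta$. Let $L'\subset\wt N$ be a linked extension of $\wt L$. Suppose $d_{L'}(l_1/\wt A\,l_2l_3)<\beta$. Apply a specialization which preserves the formula given by Lemma \ref{open}, and which does not kill the elements witnessing the links. We get a linked extension $L''$ of $L$ in $N$ with $d_{L''}(l/A)<\beta$, contrary to firmness. By symmetry the same holds for $l_2$ and $l_3$, so $\Omega_{L'}/\Omega_{\wt A}$ has dimension at least $3\beta$. As $\wt A$ is independent, the surjection $\Omega_{\wt L}\to\Omega_{L'}$ is injective. Thus $\wt L$ is firm in $\wt N$, hence pure.

By Lemmas \ref{approx} and \ref{tight}(ii), in a free or surface cut of $\wt L$ the piece containing $\wt A$ would contain all three $L_i$. So there is no such cut. Let $\psi$ be the character of an abelian cut over $\wt A$. By the same lemmas $\psi$ kills the noncyclic abelian subgroups of each $L_i$. But it is nonzero on some subgroup $E\cong\Z^2$.

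Let $\rho_i$ be a specialization onto $N_i$, obtained by conjugating by a power of $\sigma$. Looking at generators, we see that $\psi=\sum_i\psi\rho_i$ on $E$, and that $\psi\rho_i$ does not depend on the choice of $\rho_i$. Take $i$ with $\psi\rho_i$ nonzero on $E$, and $1\neq u\in E$ in its kernel. Choose $\rho_i$ with $\rho_i(u)\neq1$. Then $\rho_i(E)$ is a noncyclic abelian subgroup of $L_i$ on which $\psi$ is nonzero, a contradiction. \qed

\begin{Theorem}\label{elem}
If $N$ is nonabelian, $1\leq N$ and $M\prec N$, then $M\leq N$.
\end{Theorem}
{\em Proof.} We check (iii) of Proposition \ref{crit}. We know that $M$ is independent. Let $L=\gp{M,l}$ be firm and tight over $M$. By Lemmas \ref{triple} and \ref{approx}, for a large finitely generated $P\subset M$ a $\sigma$-invariant hull $H$ of $\gp{P,l_1,l_2,l_3}$ is tight over $P$. It is a tower by Proposition \ref{local}. Proposition \ref{three} with $K=1$ shows that $\sigma$ is trivial on $H$. So $l_1=l_2$, and by finite satisfiability $l$ lies in $M$. \qed

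\vspace{3mm}\noindent
The next result is what will allow us to count types.

\begin{Theorem}\label{countable}
Under the same hypotheses, every finite subset of $N$ lies in a countable subgroup $Q$ such that $\gp{M,Q}\leq N$.
\end{Theorem}
{\em Proof.} Let $D$ be a countable elementary substructure of $(\wt N,\sigma,N,M)$ containing the given set. Put $Q=D\cap N$ and $A=\gp{M,Q}$. Then $D=\wt Q$, and $D\leq\wt N$ by Theorem \ref{elem}. Since $(Q,Q\cap M)\prec(N,M)$, Lemma \ref{open} gives $d_N(q/M)=d_Q(q/Q\cap M)$ for tuples $q$ from $Q$. So $A$ is independent. By Proposition \ref{crit} it suffices to show that if $L=\gp{A,l}$ is firm and tight over $A$, then $L=A$.

By Lemmas \ref{triple} and \ref{approx}, there is a finitely generated $R\subset M$ such that a $\sigma$-invariant hull $X$ of $\gp{D,R,l_1,l_2,l_3}$ is tight over $\gp{D,R}$. By Proposition \ref{crit}, $X$ is a tower over $D$. Write $X=\gp{D,x}$, where $x$ is a finite $\sigma$-invariant set containing the $l_i$ and generators of $R$. Let $K$ be a sufficiently large finitely generated $\sigma$-invariant pure subgroup of $D$. Then $K$ is a tower, $H=\gp{K,x}$ is a tower over $K$, and by Lemma \ref{approx} again $H$ is tight over $\gp{K,R}$. So ${\cal C}(\Gamma,\Delta)$ is connected, by Proposition \ref{three}. We draw two conclusions.

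\vspace{2mm}\noindent
{\em Claim 1.} Every homomorphism $\psi$ from $L$ to an abelian group which kills $A$ is trivial.

Let $W$ be the abelianization of $H$ modulo $K$. Each conjugate of $\Delta$ has image of order three in $W\rtimes\gp\sigma$. By connectedness these images coincide, so $\sigma$ acts trivially on $W$. For a specialization $\rho$, the map $\psi\rho$ factors through $W$. Hence $\psi(l)=\psi\rho(l_1)=\psi\rho(l_2)=0$.

\vspace{2mm}\noindent
{\em Claim 2.} $L=\gp{A,M'}$, where $M'$ is obtained from $M$ by abelian floors.

As $M\leq L$, we can choose a tower $T\subset L$ over $M$ such that $H\subset\wt T$ and $K\subset\wt{Q'}$, where $Q'=Q\cap T$. We first check that $\wt T=T_1\otimes_MT_2\otimes_MT_3$. It is enough to see that $T\otimes_MB\to\bar N$ is injective when $B\subset\gp{N_2,N_3}$ is finitely generated over $M$. A specialization $B\to M$ induces a map $T\otimes_MB\to T$, which factors through the image in $\bar N$. Any given nontrivial element survives this map, provided that the specialization is injective on a large enough finite set. This follows from Britton's lemma along the steps of Remark \ref{basic}(ii) and (iii), because membership of the edge groups is expressed by commutation.

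By Remark \ref{basic}(i) we can move abelian floors down, and write $T$ as a tower over a group $M'$ obtained from $M$ by abelian floors, with no later abelian floor attached along a conjugate of an element of $M'$. Then $M'$ is malnormal in $T$, and likewise $\wt{M'}$ is malnormal in each $T_i'=\gp{\wt{M'},T_i}$. So the centralizers extended in one $T_i'$ do not grow in the others. Therefore $\wt T$ is the free product of $T_1',T_2',T_3'$ amalgamated over $\wt{M'}$.

The group $\wt T\rtimes\gp\sigma$ acts on the tree of this amalgam. A fundamental domain for $\wt T$ is a star, whose centre $o$ has stabilizer $\wt{M'}$ in $\wt T$ and whose three edges are permuted by $\sigma$. Edge groups are torsion-free, so each subgroup of order three fixes exactly one vertex, a translate of $o$.

Let $O=\gp{\wt{M'},\wt{Q'}}$. It is generated by subgroups fixing vertices of the star, so the $O$-translates of the star form a subtree. This subtree is $\Delta$-invariant. Hence the subgroups of $\Delta$ of order three have their fixed vertices in $Oo$. If $g,g'\in H$ and the cosets $g\Delta,g'\Delta$ have a common neighbour, it follows that $gOo$ meets $g'Oo$, so $gO=g'O$. By connectedness $H\subset O$. Applying a specialization puts $l$ in $\gp{M',Q'}$, which proves Claim 2.

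\vspace{2mm}\noindent
Thus $L$ is obtained from $A$ by successively adjoining elements, each commuting with a nontrivial element of the group so far. The intermediate groups are linked extensions of $A$, so are independent, hence pure. Suppose $L\neq A$, and consider the last proper step $L=\gp{B,t}$. By Lemma \ref{pure}(iv), $L=B*_E\gp{E,t}$ for some maximal abelian $E\subset B$. So $L$ maps onto $\gp{E,t}/E\neq1$, killing $A$. This contradicts Claim 1. \qed

\section{The simple group}
Let $G$ be the union of a chain $F_2=G_0\subset G_1\subset\cdots$, each $G_{n+1}$ being a plain floor over $G_n$. By bookkeeping we arrange that for every $n$ and every plain floor $B'$ over $G_n$, there is $m\geq n$ with $G_{m+1}=B'\otimes_{G_n}G_m$. Then $1\leq G$.

Let $B\leq G$ be finitely generated and nonabelian, and let $B'$ be a plain floor over $B$. For large $m$, $G_m$ is a tower over $B$ by Proposition \ref{crit}. For some such $m$ we have $G_{m+1}=B'\otimes_BG_m$, which is a tower over $B'$. So
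\[\mbox{$B'$ has a strong embedding in $G$ over $B$.}\tag{$**$}\]
We transfer this to the other models of $Th(G)$.

\begin{Lemma}\label{ultra}
(i) If $X_i\leq Y_i$, with $X_i$ nonabelian and $1\leq Y_i$, then the ultraproducts satisfy $X\leq Y$.
\newline (ii) Let $X$ be an ultraproduct of nonabelian towers $B_i$, and $X'$ a plain floor over $X$. Let $B_i'$ be the corresponding floors over the $B_i$, and $Y$ their ultraproduct. Then $X'\leq Y$.
\end{Lemma}
{\em Proof.} We check (ii) of Proposition \ref{crit}. In (i), a finitely generated subgroup of $Y$ lies in an ultraproduct of towers over the $X_i$, and Propositions \ref{local}(i) and \ref{push} apply.

For (ii), let $B_i'$ act on the Bass--Serre tree of its floor, or for a surface floor on the tree of the HNN extension in Remark \ref{basic}(iii). Let $Y_0\subset Y$ be the stabilizer of the component of the base vertex in the ultraproduct of these trees. Write $\Z^*$ for the ultrapower of $\Z$. By normal forms $X'\subset Y_0$, and in the three cases $Y_0$ is
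\[X*\Z,\qquad X*_E(E\times\Z^*),\qquad\gp{X_1,s\mid su^ns^{-1}=v^n\ (n\in\Z^*)},\]
where $X_1$ is the ultraproduct of the $B_i*F$. Let $L\subset Y$ be pure, finitely generated, and tight over a finitely generated nonabelian $P\subset X'$. It is solid, and finitely presented since it is a tower. By Lemma \ref{bounded} we may replace it by a twist lying in $Y_0$.

The free case is now finished. In the abelian case $\Z$ is a direct factor of every finitely generated subgroup of $\Z^*$ containing it. So $X'\leq Y_0$, and Proposition \ref{push} applies.

In the surface case $X*F\leq X_1$, by the free case and Remark \ref{basic}(i). By finite presentation, the inclusion of $L$ lifts over $P$ to an HNN extension of a tower $T\subset X_1$ over $X*F$, along a subgroup of $C_T(u)$. Let $\Lambda$ be generated by $C_T(u)$ and $s^{-1}C_T(v)s$. Then $\Lambda\cong\gp u\times\Z^r$, so $X'*_{\gp u}\Lambda$ is a tower over $X'$. Attach to it the floors of $T$, omitting those which extend the centralizer of a conjugate of $u$ or $v$, as their generators are already supplied by conjugates of $\Lambda$.

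We get a tower $T'$ over $X'$, and a factorization $L\to T'\to Y$ of the inclusion, with the first map fixing $P$ and the second fixing $X'$. Twists in $T'$ project to twists in $Y$, so $L$ is solid in $T'$. By Proposition \ref{push} it has a twist in $X'$. \qed

\begin{Proposition}\label{extend}
Let $N,N'$ be models of $Th(G)$, let $A\leq N$ be nonabelian, and let $f:A\to N'$ be a strong embedding. Then $f$ extends to a strong embedding of $N$ in an elementary extension of $N'$.
\end{Proposition}
{\em Proof.} By Proposition \ref{local} the trivial group is strong in every model. Identify $A$ with $f(A)$. We first show that any tower $T$ over $A$ embeds strongly over $A$ in an elementary extension of $N'$. Since $T\leq T*F$, we may assume $T$ plain.

Embed $N'$ elementarily in an ultrapower $G^U$, and let $V$ be a nonprincipal ultrafilter on $\omega$. Taking the $U$th power of $G\subset\prod_VG_n\subset G^V$, we find an ultrapower $G^*\succ N'$ of $G$, and an ultraproduct $X\subset G^*$ of groups $G_n$, with $N'\subset X$. We have $A\leq N'\leq G^*$ by Theorem \ref{elem}. Also $X$ is pure in $G^*$, so $A\leq X$.

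Let $A'$ be the first floor of $T$. By $(**)$ and Lemma \ref{ultra},
\[A'\leq A'\otimes_AX\leq Y\leq G^*,\]
where $Y$ is again an ultraproduct of finitely generated strong subgroups of $G$. Repeat with $(A',Y)$ in place of $(A,X)$ until $T$ is embedded.

Now let $T_\lambda$ range over the pure subgroups of $N$ which are finitely generated over $A$. They form a directed family with union $N$, and are towers over $A$. Embed each strongly over $A$ in some $N'_\lambda\succ N'$. Take ultraproducts along an ultrafilter $W$ containing the sets $\{\mu:T_\mu\supset T_\lambda\}$. Then $N\subset\prod T_\lambda\subset N^W$. The middle group is pure in $N^W$, and $N\leq N^W$ by Theorem \ref{elem}. So by Proposition \ref{crit} and Lemma \ref{ultra}(i),
\[N\leq\prod T_\lambda\leq\prod N'_\lambda,\]
and the last group is an elementary extension of $N'$. \qed

\vspace{3mm}\noindent
{\em Proof of Theorem (B).} Let $f$ be an isomorphism between nonabelian strong subgroups of $N$ and $N'$. Extend it to a strong embedding of $N$ in some $N'_1\succ N'$. Extend the inverse of this to a strong embedding of $N'_1$ in an elementary extension of $N$, and continue alternately. The union is an isomorphism between elementary extensions of $N$ and $N'$, so $f$ is elementary. If $M\leq N$ are models, applying this to the identity of $M$ gives $M\prec N$. The converse is Theorem \ref{elem}. \qed

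\vspace{3mm}\noindent
{\em Proof of Theorem (A).} $G$ is countable and admissible, so it embeds in $SL_2(\mathbb C)$ and (iii) holds. Given nontrivial $a,g\in G$, some floor of $G$ is a sphere with four holes attached along $a,a,a,g^{-1}$. Its defining relation writes $g$ as a product of three conjugates of $a$. This gives (ii).

For (i), let $M$ be a model of infinite cardinality $\kappa=\kappa^{\aleph_0}$, and let $N\succ M$ realize all $1$-types over $M$. By Theorem \ref{countable}, each element of $N$ is the first term of a countable sequence $q$ with $\gp{M,q}\leq N$. By Theorem (B), $tp(q/M)$ is determined by the equations over $M$ which $q$ satisfies. As $N$ is linear, the equations satisfied by a finite subtuple are exactly the consequences in $N$ of finitely many of them. So there are at most $\kappa^{\aleph_0}=\kappa$ types over $M$, and $Th(G)$ is stable. \qed

\section{Questions and problems}

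\begin{Problem} Is there a nonabelian stable CSA group whose maximal abelian subgroups are divisible and conjugate?
\end{Problem}
\noindent
{\em Comment.} This would be closer still to a bad group. One would add floors which extract roots and conjugate centralizers. Lemma \ref{linear} does not cover these, and linearity is our only source of chain conditions on equations.

\begin{Problem} Show that no infinite field is interpretable in $Th(G)$.
\end{Problem}
\noindent
{\em Comment.} Theorem (B) describes types of real tuples. What is missing is a description of the imaginaries.

\begin{Problem} Is there an infinite finitely generated simple stable group?
\end{Problem}
\noindent
{\em Comment.} Models of $Th(G)$ are simple and locally indicable, so none is finitely generated.

\end{document}
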